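# Spherical cubes: the sharp constant and an almost linear-time construction

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that the least surface area of a set tiling $\mathbb R^n$ by integer translations is $(\pi\sqrt8+o(1))\sqrt n$. The bound is attained by an explicit tile: a deterministic algorithm finds the translate containing a given point in $n^{1+o(1)}$ arithmetic operations. Previous tilings with surface area $O(\sqrt n)$ required exponential time. This answers the main open question of Hopkins, Impagliazzo, Kane, Liu and Ye, and gives a polynomial-time replicable mean estimator with optimal sample complexity. The construction has parallels with the chaining principle used for simultaneously good polar codes.

## 1. Introduction

A *tile* is a Borel set $T\subset\mathbb R^n$ with $\sum_{z\in\mathbb Z^n}1_T(x+z)=1$ for almost every $x$. It need not be convex or connected. Let $A(n)$ be the infimum of the perimeter $\operatorname{Per}(T)$ over all tiles. The unit cube has perimeter $2n$.

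A *rounding* is a Borel map $R:\mathbb R^n\to\mathbb Z^n$ with $\|R(x)-x\|_\infty<1$ and $R(x+z)=R(x)+z$ for $z\in\mathbb Z^n$. Then $R^{-1}(0)$ is a tile, and $R(x)$ names the translate containing $x$. We write $|x|$ for the Euclidean norm.

### Previous results

**Surface area.** Feige, Kindler and O'Donnell [1] connected $A(n)$ to parallel repetition. Building on Raz [2], Kindler, O'Donnell, Rao and Wigderson [3] constructed "spherical cubes"; see also Alon and Klartag [4]. Together with the isoperimetric inequality, their result gives
$$(\sqrt{2\pi e}-o(1))\sqrt n\le A(n)\le4\pi\sqrt n .$$
The two constants are about $4.13$ and $12.57$.

Recently Novaga and Song [5] proved the lower bound $(2\sqrt{\pi e}-o(1))\sqrt n\approx5.84\sqrt n$ for convex lattice tiles of volume one, and showed that it is sharp when the lattice may vary. For convex $\mathbb Z^n$-tiles they obtained area $O(\sqrt{n\log n})$, improving on Naor and Regev [6].

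**Computation.** The paper [3] also gives a random rounding with $\Pr[R(x)\ne R(y)]=O(|x-y|)$, which takes exponential time to evaluate.

An algorithm is *$\rho$-replicable* [7] if two runs with the same internal randomness and independent samples give the same output with probability at least $1-\rho$. Hopkins, Impagliazzo, Kane, Liu and Ye [8] proved that replicable mean estimation is computationally and statistically equivalent to constructing approximate tilings of small surface area. For Euclidean error $\varepsilon$, they showed that the optimal number of samples is $\Theta(n^2/(\varepsilon\rho)^2)$, but attained it only in exponential time. Their best polynomial-time algorithm, based on lattices of Micciancio [9], uses
$$O\!\left(\frac{n^3}{\varepsilon^2\rho^2}\cdot\frac{\log\log n}{\log n}\right)$$
samples. They leave "the construction (or hardness of) truly efficient isoperimetric tilings" as their main question.

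### New results

Call a map *fast* if it can be evaluated with $n\cdot2^{O((\log n)^{2/3})}$ arithmetic operations, comparisons and floors, and if this evaluation takes polynomial bit complexity on rational inputs. No preprocessing or advice is allowed. For a random map, the seed is part of the input.

**Theorem 1.** We have $A(n)=(\pi\sqrt8+o(1))\sqrt n$, where $\pi\sqrt8\approx8.89$. More precisely:

* **(a)** There is a fast deterministic rounding whose tile has perimeter at most $(\pi\sqrt8+o(1))\sqrt n$.
* **(b)** Every tile has perimeter at least $(\pi\sqrt8-o(1))\sqrt n$.

The tile in (a) is semialgebraic. So the closure of its interior differs from it by a null set and has ordinary surface area equal to its perimeter. After scaling by $1/(2\sqrt n)$, the cells have diameter at most $1$ and surface-to-volume ratio $O(n)$, which is the order sought in [8].

**Theorem 2.** There is a fast random rounding such that, for all $x,y$,
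$$\Pr[R(x)\ne R(y)]\le\big(2\pi/\sqrt3+o(1)\big)|x-y|.$$
No random rounding has a constant below $2\sqrt\pi-o(1)$. These constants are about $3.63$ and $3.54$.

**Theorem 3.** Let $2\le p\le\infty$ and $\varepsilon,\rho\in(0,1)$. For distributions on $\mathbb R^n$ with covariance at most the identity, there is a polynomial-time $\rho$-replicable estimator of the mean. It has $\ell_p$ error at most $\varepsilon$ with probability at least $1-\rho$, and uses
$$O\big(n^{1+2/p}/(\varepsilon\rho)^2\big)$$
samples.

By the lower bounds of [8], this is optimal for $p=2$, and optimal up to logarithmic factors for $p=\infty$.

The results are asymptotic, and our parameters are not practical. Our tile is not claimed to be convex, so we do not obtain the convex tiles or efficiently decodable lattices sought in [6] and [9].

### Method and credit

A good tile must serve both as a quantizer and as a code that resists noise. Liu, Yuan, Lyu, Ling and Bai [10] meet these two demands for polar codes by *chaining*. The indices on which the demands conflict are passed from one block to the next, where they supply frozen bits. Only an end block pays a penalty.

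This principle suggests deferring decisions, and two of our steps resemble it, without using polar codes themselves.

1. A block of coordinates never chooses its rounding. It passes a short weighted list of candidates to a larger block, and only the last block chooses. The main step is to merge two lists into one of the same length with almost no loss of stability (Section 2).
2. A short initial block of coordinates supplies the frozen randomness for all the others. This makes the tile deterministic (Section 4).

The $\sin^2$ weights and the use of Hellinger distance come from [2, 3]. The merge uses geometric subsampling, as in streaming algorithms [11], and resembles divide-and-conquer particle methods [12]. The curve in Lemma 4 is related to logarithmic-spiral gluing of embeddings [13]. The final choice uses exponential clocks, as in [14].

In the lower bound, the combination of Gaussian smoothing with the Milman–Neeman theorem [15] is due to Novaga and Song [5]. The new ingredient there is a sharp heat-flow estimate specific to $\mathbb Z^n$ (Lemmas 8 and 9).

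## 2. Merging two lists

In Sections 2–4, $n$ is sufficiently large. Put
$$h=\lceil\log_2n\rceil,\quad L=\lceil h^{2/3}\rceil,\quad K=2^{3L},\quad B=K^5,\quad \eta=K^{-1/4},\quad\zeta=n^{-3}.$$
Then $h/L^2\to0$, $B=n^{o(1)}$, and $e^{-\sqrt K/8}$ decays faster than every power of $n$.

Let $\Delta$ be the set of probability vectors on $I=\{0,\dots,B\}$. For nonnegative vectors put $d(p,p')=|\sqrt p-\sqrt{p'}|$, with square roots taken entrywise.

For probability vectors, $d(p,p')^2=2-2\langle\sqrt p,\sqrt{p'}\rangle$. Since $1-ab\le(1-a)+(1-b)$ on $[0,1]^2$,
$$d(p\otimes q,p'\otimes q')^2\le d(p,p')^2+d(q,q')^2.\tag{1}$$
The identity $|u-v|^2=(|u|-|v|)^2+|u||v|\,\big|u/|u|-v/|v|\big|^2$ gives
$$d\!\left(\frac r{\|r\|_1},\frac{r'}{\|r'\|_1}\right)^2\le\frac{d(r,r')^2}{\min(\|r\|_1,\|r'\|_1)}.\tag{2}$$

### A window on the logarithmic scale

Let $\beta$ be the quadratic B-spline. It equals $s^2/2$ on $[0,1]$, $3/4-(s-3/2)^2$ on $[1,2]$, $(3-s)^2/2$ on $[2,3]$, and zero elsewhere. It satisfies $\sum_{k\in\mathbb Z}\beta(s+k)=1$ and $\beta'^2\le2\beta$.

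Let $\lambda$ be the piecewise linear interpolation of $\log_2$ at the powers of two. Thus $\lambda(2z)=\lambda(z)+1$ and $0<z\lambda'(z)\le2$. Define
$$F(t)=\frac1L\,\beta\!\left(\frac tL+6\right),\qquad g(z)=zF(\lambda(z)),\qquad g(0)=0.$$
Then $0\le g\le1/K$, and $g$ is positive exactly on $(K^{-2},K^{-1})$.

**Lemma 4.** For $w,w'\ge0$,
$$\sum_{j\in\mathbb Z}2^{-j}g(2^jw)=w,\tag{3}$$
$$\sum_{j\in\mathbb Z}2^{-j}\Big(\sqrt{g(2^jw)}-\sqrt{g(2^jw')}\Big)^2\le\Big(1+\frac{24}{L^2}\Big)(\sqrt w-\sqrt{w'})^2.\tag{4}$$

*Proof.* Splitting $j$ into residue classes modulo $L$ shows that $\sum_jF(t+j)=1$. This gives (3).

Put $\varphi=\sqrt F$. It is Lipschitz, with $\varphi'^2\le1/(2L^3)$, and its support has length $3L$. Hence, for almost every $t$,
$$\sum_j\varphi(t+j)^2=1,\qquad\sum_j(\varphi\varphi')(t+j)=0,\qquad\sum_j\varphi'(t+j)^2\le\frac3{2L^2}.$$
Consider the curve $\Psi(u)=\big(u\,\varphi(\lambda(u^2)+j)\big)_{j\in\mathbb Z}$ in $\ell_2$. It is locally Lipschitz for $u>0$ and tends to $\Psi(0)=0$ as $u\to0$. Its derivative has entries $\varphi+2u^2\lambda'(u^2)\varphi'$, so
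$$|\Psi'(u)|^2\le1+16\cdot\frac3{2L^2}.$$
The left side of (4) equals $|\Psi(\sqrt w)-\Psi(\sqrt{w'})|^2$. ∎

### The merge

An *item* is a triple $e=(a,b,k)\in I\times I\times\{1,\dots,K^2\}$. There are at most $B^3$ items. A *merge seed* gives each item a multiplier and a bucket, all chosen independently:

* The multiplier $M_e$ equals $2^j$ with probability $2^{-j}$ for $1\le j\le45L$, and is $0$ otherwise. Thus $M_e\le B^3$ and $\mathbb EM_e=45L$.
* The bucket is uniform in $\{1,\dots,B\}$.

A merge seed can be generated from $60LB^3$ fair bits.

Given $p,q\in\Delta$, set $w_e=p_aq_b/K^2$ and $z_e=M_ew_e$. For a bucket $c$, let $z_{(1)}\ge z_{(2)}$ be its two largest values $z_e$, padding with zeros if needed. Put
$$r_c=g(z_{(1)})\,\chi(z_{(2)})^2,\qquad\chi(z)=\min\{1,\max\{0,2-2K^2z\}\}.$$
Finally put $r_0=\zeta$ and $\operatorname{Merge}(p,q)=r/\|r\|_1\in\Delta$.

If $c\ge1$ and $r_c>0$, then $z_{(1)}>K^{-2}>z_{(2)}$. We call the unique maximizing item the *owner* of $c$.

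Call an item *live* if $z_e>K^{-2}/2$. Summing a geometric series gives
$$\Pr[e\text{ is live}]\le4K^2w_e.\tag{5}$$
If bucket $c$ has at most one live item, then $r_c=\sum_{e\in c}g(z_e)$.

**Lemma 5.** Fix $p,q,p',q'\in\Delta$.

**(a)** $\Pr[\|r\|_1<1-\eta]\le3e^{-\sqrt K/8}$.

**(b)** If both merges use the same seed, then
$$\mathbb E\,d\big(\operatorname{Merge}(p,q),\operatorname{Merge}(p',q')\big)^2\le\Big(1+\frac{25}{L^2}\Big)\big(d(p,p')^2+d(q,q')^2\big).$$
For each individual seed, the inequality holds with the factor $20KB^3/\zeta$ instead.

*Proof.* (a) Since $w_e\le K^{-2}$, the terms $j\le0$ in (3) vanish. The terms $j>45L$ vanish if $w_e\ge1/(KB^3)$. So $\mathbb Eg(z_e)\le w_e$, with equality except on items of total weight at most $1/K$.

Thus $Y=\sum_eg(z_e)$ has mean at least $1-1/K$, and $\sum_e\mathbb Eg(z_e)^2\le1/K$. The lower-tail inequality for independent nonnegative summands, which follows from $e^{-x}\le1-x+x^2/2$, gives
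$$\Pr[Y\le\mathbb EY-\eta/2]\le\exp\!\Big(-\frac{(\eta/2)^2}{2/K}\Big)=e^{-\sqrt K/8}.$$

By (5) and Chernoff's bound, more than $8K^2$ items are live with probability at most $e^{-4K^2/3}$. Suppose at most $8K^2$ are live, and reveal their buckets one at a time. Each lands in the bucket of an earlier live item with conditional probability at most $8K^2/B$. So this happens at least $\lceil\sqrt K\rceil$ times with probability at most $(64K^4/B)^{\sqrt K}=(64/K)^{\sqrt K}$.

Outside these three events, at most $2\sqrt K$ live items share a bucket with another live item. Therefore
$$\|r\|_1\ge Y-2/\sqrt K\ge1-1/K-\eta/2-2/\sqrt K\ge1-\eta.$$

(b) Call an item *active* if it is live in at least one of the two merges. If bucket $c$ has at most one active item, then
$$(\sqrt{r_c}-\sqrt{r'_c})^2=\sum_{e\in c}\Big(\sqrt{g(z_e)}-\sqrt{g(z'_e)}\Big)^2.$$
By (4), these buckets contribute at most $(1+24/L^2)\,d(w,w')^2$ to $\mathbb E\,d(r,r')^2$.

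Now consider an arbitrary bucket. The function $\sqrt{g(u_1^2)}\,\chi(u_2^2)$ is $2$-Lipschitz in $u_1$, by the term $j=0$ of (4). It is $4\sqrt K$-Lipschitz in $u_2$. Hence it is $\sqrt{20K}$-Lipschitz jointly. Sorting a vector is $1$-Lipschitz in the Euclidean norm. Also, $r_c$ does not change if every value below $K^{-2}/2$ is raised to $K^{-2}/2$. It follows that
$$(\sqrt{r_c}-\sqrt{r'_c})^2\le20K\sum_{e\in c,\ e\text{ active}}M_e(\sqrt{w_e}-\sqrt{w'_e})^2.\tag{6}$$

Given $M_e$, the probability that some other active item shares the bucket of $e$ is at most $8K^2/B$, by (5). So buckets with two or more active items contribute, in expectation, at most
$$20K\cdot45L\cdot\frac{8K^2}B\,d(w,w')^2=\frac{7200L}{K^2}\,d(w,w')^2.$$

It remains to normalize using (2). When $\|r\|_1$ and $\|r'\|_1$ are both at least $1-\eta$, this costs a factor $1/(1-\eta)$. For every seed, (6) and $r_0=r'_0=\zeta$ bound the squared output distance by $(20KB^3/\zeta)\,d(w,w')^2$. By (a), the remaining seeds therefore contribute $o(L^{-2})\,d(w,w')^2$.

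Both $\eta$ and $L/K^2$ are $o(L^{-2})$. Since $d(w,w')=d(p\otimes q,p'\otimes q')$, inequality (1) completes the proof. ∎

## 3. The random rounding

We define a rounding of $\mathbb R^m$ for any $m\le n$, using the parameters above. Pad $x$ with zeros to $2^h$ coordinates, and place these at the leaves of a complete binary tree. Padding coordinates are deleted from the output.

Each node carries a vector in $\Delta$. Each index of positive weight has a *label*, which is either the symbol $\bot$ or an integer vector indexed by the leaves below the node.

**Leaves.** Let $Q$ be the degree-$L$ Taylor polynomial of $\sin(\pi t/2)$ at zero, with coefficients rounded to $L$ binary places. Then $Q(0)=0$, and $Q\to\sin(\pi t/2)$ in $C^1[0,1]$. At leaf $i$, put $t=2\operatorname{dist}(x_i,\mathbb Z)$. Give indices $1$ and $2$ the weights
$$\frac{Q(1-t)^2}{Q(t)^2+Q(1-t)^2}\qquad\text{and}\qquad\frac{Q(t)^2}{Q(t)^2+Q(1-t)^2},$$
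and the labels $\lfloor x_i+1/2\rfloor$ and $\lfloor x_i\rfloor$, respectively. Each weight vanishes where its label jumps. By the $C^1$ convergence, the square root of the leaf vector is $(\pi+o(1))$-Lipschitz in $x_i$.

**Internal nodes.** Draw one independent merge seed for each of the $h$ levels. A node merges the vectors of its children, using the seed of its level. Index $0$ has label $\bot$. An index with owner $(a,b,k)$ receives the concatenation of the children's labels of $a$ and $b$, or $\bot$ if either of these is $\bot$.

Let $p(x)$ be the vector at the root.

**Lemma 6.** There is $\Gamma=\pi+o(1)$ such that the following hold.

**(a)** For every choice of merge seeds, $\sqrt p$ is Lipschitz and $\mathbb Z^m$-periodic. The label of $a$ is locally constant on $\{x:p_a(x)>0\}$. Every label other than $\bot$ is at $\ell_\infty$ distance less than $1$ from $x$. Shifting $x$ by $z\in\mathbb Z^m$ shifts these labels by $z$ and preserves $\bot$.

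**(b)** $\mathbb E\,d(p(x),p(y))^2\le\Gamma^2|x-y|^2$.

**(c)** For every $x$, the expected total weight of indices labelled $\bot$ is at most $5/n^2$.

*Proof.* Part (a) follows by induction on the level. The Lipschitz property uses the last statement of Lemma 5. Owners are locally constant because the inequalities $z_{(1)}>K^{-2}>z_{(2)}$ are strict.

For (b), sum the squared distances between the vectors for $x$ and for $y$ over the nodes of one level. Condition on the lower seeds and apply Lemma 5(b) to each node. The expected sum grows by a factor at most $1+25/L^2$ per level, and $(1+25/L^2)^h=1+o(1)$. This uses no independence between nodes of the same level.

For (c), let $b_k$ be the largest expected $\bot$-weight at a node of level $k$, so $b_0=0$. If $e$ owns $c$, then $r_c\le g(z_e)$. Conditionally on the lower seeds, $\mathbb Eg(z_e)\le w_e$. The probability in Lemma 5(a) is at most $\zeta$. Hence
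$$b_k\le\frac{2b_{k-1}+\zeta}{1-\eta}+\zeta,\qquad\text{so}\qquad b_k+2\zeta\le\frac2{1-\eta}(b_{k-1}+2\zeta).$$
Thus $b_h\le2\zeta\,2^h(1-\eta)^{-h}\le5/n^2$. ∎

**The final choice.** Draw independent uniform $U_0,\dots,U_B,\theta\in[0,1)$. Define *clocks*
$$E_a=f\big((1-B^{-2})U_a\big),\qquad f(u)=\sum_{k=1}^{B^3}\frac{u^k}k.$$
The *winner* at $x$ is the index minimizing $E_a/p_a(x)$ among those with $p_a(x)>0$. Ties go to the least index. Let $R(x)$ be the winner's label, unless that label is $\bot$, in which case let $R(x)=(\lfloor x_i+\theta\rfloor)_i$. By Lemma 6(a), $R$ is a rounding.

The clocks are a rational substitute for exponential variables. Since $f(u)\le-\ln(1-u)$, the density of $E_a$ at $f(u)$ is
$$\frac{1-u}{(1-B^{-2})(1-u^{B^3})}\le\frac{e^{-f(u)}}{(1-B^{-2})(1-e^{-B})}.$$
So their joint density is at most $\kappa=1+o(1)$ times that of independent standard exponentials. With exponential clocks, $a$ wins with probability $p_a$. In particular, for every $x$,
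$$\Pr[\text{the winner at }x\text{ has label }\bot]\le6/n^2.\tag{7}$$

**Running time.** There are fewer than $2n$ merges, each taking $B^{O(1)}$ operations. We store pointers to owners and reconstruct only the winning label. This gives $n\cdot2^{O((\log n)^{2/3})}$ operations.

For the bit complexity, suppose the two children have common denominators $D_1$ and $D_2$, and put $D=K^2D_1D_2$. On $(0,1]$, the linear pieces of $\lambda$ and $\chi$ have integer coefficients. So $r$ has common denominator $2L^3n^3D^5$. The normalized vector has a common denominator at most $B+1$ times as large. Bit lengths at successive levels therefore satisfy $\ell_k\le10\ell_{k-1}+O(\log n)$, and they stay polynomial over $h$ levels. Hence $R$ is fast.

### Stability

Put $\mathcal D(x,y)=\Pr[R(x)\ne R(y)]$. This is a pseudometric.

**Lemma 7.** There is a finite $C_n$ with $\mathcal D(x,y)\le C_n|x-y|$ for all $x,y$.

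Suppose also that $t\mapsto\sqrt{p(x+tu)}$ is differentiable at $0$ for every choice of merge seeds. For $p_a(x)>0$, put $S_a=\frac d{dt}\ln p_a(x+tu)\big|_{t=0}$. Given the merge seeds, let $J,J'$ be independent samples from $p(x)$. Then
$$\limsup_{t\downarrow0}\frac{\mathcal D(x,x+tu)}t\le\frac\kappa2\,\mathbb E|S_J-S_{J'}|+\frac{6\|u\|_1}{n^2},\qquad\mathbb ES_J^2\le4\Gamma^2|u|^2.\tag{8}$$

*Proof.* There are finitely many merge seeds, so averaging over them commutes with limits. The last inequality then follows from Lemma 6(b) and $p_aS_a^2=4\big(\frac d{dt}\sqrt{p_a}\big)^2$.

The outputs at $x$ and $y$ can differ in three ways.

*Case 1: the winner $a$ is the same, but its labels differ.* By Lemma 6(a), $p_a$ vanishes somewhere on the segment from $x$ to $y$. Since $\sqrt{p_a}$ is Lipschitz, $p_a(x)=O_n(|x-y|^2)$. So this case has probability $O_n(|x-y|^2)$.

*Case 2: both labels are $\bot$, and the shifted floors differ.* The shift $\theta$ is independent of the winners. By (7), this case has probability at most $6\|x-y\|_1/n^2$.

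*Case 3: the winners differ.* Fix the merge seeds, and write $p=p(x)$ and $q=p(y)$. At the cost of a factor $\kappa$, assume the clocks are exponential. If $p_a,q_a>0$, conditioning on $E_a$ gives
$$\Pr[a\text{ wins at both points}]=\Big(\sum_b\max\{p_b/p_a,\ q_b/q_a\}\Big)^{-1}.\tag{9}$$
This is at least $\min(p_a,q_a)/\sum_b\max(p_b,q_b)$. Summing over $a$ shows that the winners differ with probability at most $\|p-q\|_1\le2d(p,q)$. With Cases 1 and 2 and $\mathcal D\le1$, this proves the first claim.

Now take $y=x+tu$. Indices with $p_b=0$ have $q_b=O(t^2)$. Expanding (9) gives
$$p_a-t\sum_{b:\,p_b>0}p_ap_b(S_b-S_a)_++o(t).$$
Summing over $a$, the winners differ with probability $\frac t2\sum_{a,b}p_ap_b|S_a-S_b|+o(t)$. This proves (8). ∎

**Proof of the upper bound in Theorem 2.** Let $S,S'$ be independent real random variables with the same quantile function $\Theta$. By Cauchy–Schwarz,
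$$\mathbb E|S-S'|=2\int_0^1(2s-1)\Theta(s)\,ds\le\frac2{\sqrt3}\sqrt{\mathbb ES^2}.$$
Apply this conditionally on the merge seeds, and then use Jensen's inequality. The limsup in (8) is at most $(2\kappa\Gamma/\sqrt3+6n^{-3/2})|u|$.

The differentiability hypothesis holds at almost every point of any line in direction $u$. The function $t\mapsto\mathcal D(x,x+tu)$ is Lipschitz. By the triangle inequality, its derivative obeys the same bound almost everywhere. Integrate over $[0,1]$ with $u=y-x$ and $m=n$. ∎

## 4. The deterministic tile

We use the following standard facts [16, 17]. For a Borel set $T$ of finite volume, the limit
$$V_u(T)=\lim_{t\downarrow0}\frac{\operatorname{vol}(T\,\triangle\,(T-tu))}t$$
exists in $[0,\infty]$. For a standard Gaussian vector $G$, we have $\operatorname{Per}(T)=\sqrt{\pi/2}\;\mathbb EV_G(T)$. If the perimeter is finite, then $V_u(T)=\int_{\partial^*T}|\langle\nu,u\rangle|$, where $\nu$ is the unit normal on the reduced boundary $\partial^*T$.

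Suppose $T=R^{-1}(0)$ for a rounding $R$. The event $R(X)\ne R(X+tu)$ is periodic in $X$, and $T$ is a fundamental domain. So, for $X$ uniform in $[0,1)^n$,
$$V_u(T)=2\lim_{t\downarrow0}\frac{\Pr[R(X)\ne R(X+tu)]}t.\tag{10}$$

**Proof of Theorem 1(a).** Put $s=60LB^3h+B+2=n^{o(1)}$ and $m=n-s$. Write a point as $(\xi,x)\in\mathbb R^s\times\mathbb R^m$.

We read a seed $\omega(\xi)$ from the fractional parts of $\xi$. The first $60LB^3h$ coordinates give one bit each, according to whether the fractional part is at least $1/2$. The remaining fractional parts are $U_0,\dots,U_B,\theta$. Define
$$\widehat R(\xi,x)=\big(\lfloor\xi\rfloor,\ R_{\omega(\xi)}(x)\big),\qquad T=\widehat R^{-1}(0).$$
This is a fast deterministic rounding. The set $T$ is bounded and is described by finitely many arithmetic operations and comparisons. Hence it is semialgebraic and has finite perimeter. Writing $\nu=(\nu_\xi,\nu_x)$, we have
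$$\operatorname{Per}(T)\le\sum_{j=1}^sV_{e_j}(T)+\int_{\partial^*T}|\nu_x|.\tag{11}$$

*Seed directions.* Along a bit coordinate, $\widehat R$ changes at most twice per period. The same holds along a clock coordinate, because increasing one clock changes the winner at most once. Along $\theta$, it changes once per period unless the winning label is $\bot$, in which case it changes at most $n+1$ times. By (7), the average number of changes is at most $2$ in each seed direction. By (10), the sum in (11) is at most $4s$.

*Other directions.* Uniform $\xi$ gives exactly the seed distribution of Section 3. By Rademacher's theorem, for almost every $x$ the map $\sqrt p$ is differentiable at $x$ for all merge seeds. Put $\sigma_a=\nabla\ln p_a(x)$.

Apply (10), Lemma 7 and the reverse Fatou lemma, which is justified by $\mathcal D(x,y)\le C_n|x-y|$. For $u\in\mathbb R^m$ we get
$$V_{(0,u)}(T)\le\kappa\int_{[0,1)^m}\mathbb E|\langle\sigma_J-\sigma_{J'},u\rangle|\,dx+\frac{12\|u\|_1}{n^2}.$$
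Average over a standard Gaussian $u$ and multiply by $\sqrt{\pi/2}$:
$$\int_{\partial^*T}|\nu_x|\le\kappa\int_{[0,1)^m}\mathbb E|\sigma_J-\sigma_{J'}|\,dx+\frac{12}n.$$
Since $J,J'$ are conditionally independent with the same law, summing the last inequality of (8) over the coordinate directions gives
$$\mathbb E|\sigma_J-\sigma_{J'}|^2\le2\,\mathbb E|\sigma_J|^2\le8\Gamma^2m.$$
Therefore
$$\operatorname{Per}(T)\le\kappa\Gamma\sqrt{8n}+4s+12/n=(\pi\sqrt8+o(1))\sqrt n.\qquad∎$$

## 5. The matching lower bound

This section is independent of the construction and uses its own notation. Let $T$ be a tile of finite perimeter. Let $\phi_t$ be the density of $N(0,tI_n)$, and put $v_t=1_T*\phi_t$. Then
$$0<v_t\le1,\qquad\int v_t=1,\qquad\sum_{z\in\mathbb Z^n}v_t(x+z)=1.$$
Fix $\varepsilon\in(0,1)$, and put
$$\delta_n=2(\varepsilon n)^{-\varepsilon/2},\qquad c=\frac{2\pi^2}{(1+\varepsilon)^3}.$$

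A tile meets almost every axis-parallel line in a set of length at most one. The next lemma shows that the resulting Poincaré inequality survives smoothing, on average over the axes.

**Lemma 8.** Let $v=v_t$ and $f=v^{(1+\varepsilon)/2}$. Then
$$\int|\nabla f|^2\ge\frac{\pi^2n}{(1+\varepsilon)^2}\Big(\int f^2-\delta_n\Big).$$

*Proof.* Put $O_i=\sum_{k\in\mathbb Z\setminus\{0\}}\int v(x)v(x+ke_i)\,dx$. The vectors $ke_i$ are distinct lattice points, so
$$\sum_{i=1}^nO_i\le\int v(x)\sum_{z\in\mathbb Z^n}v(x+z)\,dx=1.\tag{12}$$

Fix $i$ and a line $\ell$ parallel to $e_i$. The function $v$ is integrable on $\ell$. Let $A_s=\{v>s\}\cap\ell$, and let $a_s$ be its length. Let $\mu_\ell$ be the least level $s$ with $a_s\le1+\varepsilon$. Define $\bar v=\min(v,\mu_\ell)$ on $\ell$. Doing this on all lines parallel to $e_i$ defines $\bar v$ on $\mathbb R^n$.

For $0<s<\mu_\ell$, we have $a_s>1+\varepsilon$. Identify $\ell$ with $\mathbb R$ and put $N(y)=\sum_k1_{A_s}(y+k)$. Then
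$$\sum_{k\ne0}\operatorname{length}\big(A_s\cap(A_s-k)\big)=\int_0^1(N^2-N)\ge a_s^2-a_s\ge\varepsilon a_s.$$
Multiply by $2s$ and integrate over $0<s<\mu_\ell$. Since $v(y)v(y+k)\ge\min(v(y),v(y+k))^2$, we obtain
$$\sum_{k\ne0}\int_\ell v(y)v(y+k)\,dy\ge\varepsilon\int_\ell\bar v^2.$$
Integrating over all the lines gives $\int\bar v^2\le O_i/\varepsilon$. Put $\bar f=\bar v^{(1+\varepsilon)/2}$. By Hölder's inequality,
$$\int\bar f^2\le\Big(\int\bar v\Big)^{1-\varepsilon}\Big(\int\bar v^2\Big)^\varepsilon\le(O_i/\varepsilon)^\varepsilon.$$

On each line, $\{v>\mu_\ell\}$ is a disjoint union of open intervals of length at most $1+\varepsilon$. The function $f-\bar f$ vanishes outside these intervals and has derivative $\partial_if$ inside them. By Wirtinger's inequality and $\|f\|_2\le1$,
$$\frac{(1+\varepsilon)^2}{\pi^2}\int(\partial_if)^2\ge\|f-\bar f\|_2^2\ge\int f^2-2(O_i/\varepsilon)^{\varepsilon/2}.$$
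Sum over $i$, using (12) and the concavity of $y\mapsto y^{\varepsilon/2}$. ∎

**Lemma 9.** For $t>0$, we have $\int v_t^{1+\varepsilon}\le e^{-\varepsilon cnt}+\delta_n$.

*Proof.* Put $\Phi(t)=\int v_t^{1+\varepsilon}\le1$. The heat equation $\partial_tv_t=\frac12\Delta v_t$, integration by parts and Lemma 8 give
$$\Phi'(t)=-\frac{2\varepsilon}{1+\varepsilon}\int\big|\nabla v_t^{(1+\varepsilon)/2}\big|^2\le-\varepsilon cn\,(\Phi(t)-\delta_n).$$
The integration by parts is valid because all derivatives of $v_t$ are integrable, and so is $|\nabla v_t|^2/v_t\le1_T*(|\nabla\phi_t|^2/\phi_t)$. Grönwall's inequality finishes the proof. ∎

Let $\gamma$ be standard Gaussian measure, and let $P_\gamma$ be perimeter weighted by its density. We use the following theorem.

**Gaussian multi-bubble theorem** (Milman and Neeman [15]). Let $2\le q\le N+1$. Among partitions of $\mathbb R^N$ into $q$ cells of prescribed positive Gaussian measures, the sum of the Gaussian perimeters is minimized by the Voronoi cells of $q$ equidistant points.

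Taking the product of all cells with a Euclidean space preserves their measures and perimeters. So any partition into $q$ cells of positive measure, in any dimension, has perimeter sum at least that of a model partition
$$C_j=\{y\in\mathbb R^q:\ y_j+b_j\ge y_i+b_i\text{ for all }i\},\qquad j=1,\dots,q,$$
where the offsets $b_j$ are chosen to give the same measures.

Let $m_k\ge0$ be the expected maximum of $k$ independent standard Gaussians. Recall that $m_k\sim\sqrt{2\ln k}$. The next lemma is a variant of the comparison in [5, §2.1]. We prove it for general tiles.

**Lemma 10.** For $t,\tau>0$ and every integer $k\ge1$,
$$\sqrt t\,\operatorname{Per}(T)\ge\sqrt2\,m_k\Big(\int_{\{v_t\le\tau\}}v_t-k\tau\Big).$$

*Proof.* First consider a model partition. Let $Y$ be standard Gaussian in $\mathbb R^q$, and let $W$ be the index of its cell. The outer normal of $C_j$ on its interface with $C_i$ is $(e_i-e_j)/\sqrt2$. The divergence theorem gives $\int_{C_j}y_j\,d\gamma=P_\gamma(C_j)/\sqrt2$.

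Let $W'$ be any random index with the same law as $W$, coupled arbitrarily with $Y$. Since $Y_W+b_W\ge Y_{W'}+b_{W'}$ and $\mathbb Eb_W=\mathbb Eb_{W'}$,
$$\sum_jP_\gamma(C_j)=\sqrt2\,\mathbb EY_W\ge\sqrt2\,\mathbb EY_{W'}.\tag{13}$$

Now fix $x$, and consider the cells $\Omega_z=(T-z-x)/\sqrt t$ for $z\in\mathbb Z^n$. Their Gaussian measures are $v_t(x+z)$. Choose a finite set $Z$ of indices with $v_t(x+z)\le\tau$, and let $\alpha$ be the total measure of these cells. We claim that
$$\sum_{z\in\mathbb Z^n}P_\gamma(\Omega_z)\ge\sqrt2\,m_k(\alpha-k\tau).\tag{14}$$

This is trivial if $\alpha<k\tau$, so assume $\alpha\ge k\tau$. Unite all cells outside $Z$ into one cell, which does not increase the perimeter sum. Then pass to the model partition with the same measures.

The numbers $kv_t(x+z)/\alpha$, for $z\in Z$, lie in $[0,1]$ and sum to $k$. So they are the inclusion probabilities of some random $k$-element subset of $Z$. Define $W'$ as follows. With probability $\alpha$, and independently of $Y$, draw such a subset and choose its index with the largest coordinate of $Y$. Otherwise choose the united cell. By symmetry, $W'$ has the required law, and $\mathbb EY_{W'}=\alpha m_k$. Thus (13) proves (14).

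Let $Z$ increase to the set of all $z$ with $v_t(x+z)\le\tau$, and integrate (14) over $x\in[0,1)^n$. Since
$$P_\gamma(\Omega_z)=\sqrt t\int_{\partial^*T}\phi_t(y-z-x)\,d\mathcal H^{n-1}(y),$$
the left side integrates to $\sqrt t\,\operatorname{Per}(T)$. The mass $\alpha$ integrates to $\int_{\{v_t\le\tau\}}v_t$. ∎

**Proof of Theorem 1(b).** Fix a large constant $C$, and take
$$t=C/n,\qquad\tau=e^{-(1-\varepsilon)cC},\qquad k=\lfloor\varepsilon/\tau\rfloor.$$
By Lemma 9,
$$\int_{\{v_t>\tau\}}v_t\le\tau^{-\varepsilon}\int v_t^{1+\varepsilon}\le e^{-\varepsilon^2cC}+\tau^{-\varepsilon}\delta_n.$$
The last term does not depend on $T$ and tends to zero as $n\to\infty$. Lemma 10 therefore gives
$$\liminf_{n\to\infty}\frac{A(n)}{\sqrt n}\ge\frac{\sqrt2\,m_k}{\sqrt C}\big(1-\varepsilon-e^{-\varepsilon^2cC}\big).$$
As $C\to\infty$, we have $m_k\sim\sqrt{2(1-\varepsilon)cC}$, so the right side tends to $2(1-\varepsilon)^{3/2}\sqrt c$. As $\varepsilon\to0$, this tends to $2\sqrt{2\pi^2}=\pi\sqrt8$. ∎

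**Proof of the lower bound in Theorem 2.** Suppose a random rounding satisfies $\Pr[R(x)\ne R(y)]\le b|x-y|$ for all $x,y$, and let $T=R^{-1}(0)$. By (10) and Fatou's lemma, $\mathbb EV_u(T)\le2b|u|$. Averaging over Gaussian $u$ gives
$$A(n)\le\mathbb E\operatorname{Per}(T)\le b\sqrt{2\pi n}.$$
Theorem 1(b) now gives $b\ge2\sqrt\pi-o(1)$. ∎

## 6. Replicable mean estimation

**Proof of Theorem 3.** Theorem 2 gives a random rounding with $\Pr[R(x)\ne R(y)]\le C_0|x-y|$ for an absolute constant $C_0$. In the finitely many small dimensions, use $(\lfloor x_i+\theta\rfloor)_i$ and enlarge $C_0$.

Let $\mu$ be the true mean, and let $\hat\mu$ be the empirical mean of $M$ samples. Then $\mathbb E|\hat\mu-\mu|^2\le n/M$. Choose a rational $a$ between $\varepsilon/(4n^{1/p})$ and $\varepsilon/(2n^{1/p})$, and output $aR(\hat\mu/a)$.

Two runs with the same $R$ and independent empirical means $\hat\mu,\hat\mu'$ disagree with probability at most
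$$\frac{C_0}a\,\mathbb E|\hat\mu-\hat\mu'|\le\frac{4C_0n^{1/p}}\varepsilon\sqrt{\frac{2n}M}.$$
The $\ell_p$ error is at most $\varepsilon/2+|\hat\mu-\mu|$. By Markov's inequality, it exceeds $\varepsilon$ with probability at most $4n/(M\varepsilon^2)$. Both probabilities are at most $\rho/2$ when $M$ is a sufficiently large constant times $n^{1+2/p}/(\varepsilon\rho)^2$.

Finally, finitely many random bits suffice. Truncate the variables $U_0,\dots,U_B,\theta$ to $\ell$ binary places, one at a time. As noted in Section 4, the output at a fixed input changes at most once along each clock variable, and at most $n$ times along $\theta$. So truncation changes the output with probability at most $(B+1+n)2^{-\ell}$. This is at most $\rho/4$ for some $\ell=O(\log(n/\rho))$. The resulting estimator is $\rho$-replicable and runs in polynomial time. ∎
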